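\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{constr}[thm]{Construction}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On breadth-first constructions of non-orientable Brownian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that uniform bipartite quadrangulations with $n$ faces of a fixed closed non-orientable surface, with distances divided by $n^{1/4}$, converge in distribution for the Gromov--Hausdorff--Prokhorov topology. No subsequence is extracted. The limit is almost surely homeomorphic to the surface and has Hausdorff dimension $4$. It is obtained from a breadth-first tree by gluing points of equal height. Together with the known orientable case, this provides a Brownian surface of every closed topological type.
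\end{abstract}

\section{Introduction and definitions}\label{sec:intro}

The subject of this paper is the large-scale geometry of random maps on surfaces such as the projective plane and the Klein bottle. Their scaling limits will be built from real trees by a gluing that leaves distances to the root unchanged. We describe this gluing first, in a deterministic setting.

Let $g$ be a continuous function on a circle $\T$. The \emph{cost} of a closed arc $A$ with endpoints $s,t$ is $g(s)+g(t)-2\min_Ag$. Let $d_g(s,t)$ be the smaller of the costs of the two arcs joining $s$ and $t$. This is a pseudo-metric, and the quotient space is a real tree. We root it at a point $s_*$ where $g$ is minimal.

Let $\approx$ be an equivalence relation on $\T$ that is \emph{horizontal}, in the sense that $g$ is constant on each class. A \emph{chain} is a finite sequence of points of $\T$ in which each step is either an \emph{identification} $s\approx t$, of cost zero, or a \emph{link} along an arc, with the cost of that arc. Write $D_{g,\approx}(s,t)$ for the infimum of the total costs of chains from $s$ to $t$. It is the largest pseudo-metric that is bounded by $d_g$ and vanishes on $\approx$. Since $\approx$ is horizontal,
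\begin{equation}\label{eq:basic}
|g(s)-g(t)|\le D_{g,\approx}(s,t)\le d_g(s,t),\qquad D_{g,\approx}(s_*,t)=g(t)-\min g .
\end{equation}
The tree coded by $g$ thus plays the part of a breadth-first spanning tree of the glued space, and the glued points play the part of the cut locus of the root.

Miermont and Sen \cite{MS} gave constructions of this kind for the scaling limits of connected graphs with fixed surplus and of unicellular maps. There the cut locus is finite. To show that the glued space is the right one, they explore a single uniformly distributed map in two different ways, and conclude that the two resulting limits have the same law. A similar comparison appears in our proof for surfaces, where the cut locus is infinite and carries all the topology.

Let $S$ be a closed connected surface, and let $Q_n$ be uniform among the rooted bipartite quadrangulations of $S$ with $n$ faces. For the sphere, Le Gall \cite{LG13} and Miermont \cite{Mi13} proved that $Q_n$, with distances divided by $n^{1/4}$, converges to the Brownian sphere. For the other orientable surfaces, Bettinelli \cite{Be10,Be12} constructed subsequential limits and found their dimension and topology, and Bettinelli and Miermont \cite{BM2} proved convergence. For non-orientable $S$, Chapuy and Do\l\k{e}ga \cite{CD} found an encoding of $Q_n$ by a labeled unicellular map. They deduced that the radius and the distance profile seen from one vertex converge, and proposed the encoding as a route to Brownian surfaces of arbitrary type. Bettinelli \cite{Be22} reformulated and extended their bijection. To our knowledge, the convergence of the metric space $Q_n$ has remained open for every non-orientable $S$. We prove it here, and we determine the topology of the limit.

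\medskip
\noindent{\bf Comments on the role of orientation:}
In the orientable encoding, each corner of the unicellular map is joined to the next corner with a smaller label, always turning the same way. As a result $Q_n$ splits along geodesics into planar pieces of a standard kind, which is the starting point of \cite{BM2}. On a non-orientable surface no such rule exists. A direction has to be chosen for each boundary component of each ball around the base vertex, and the choices made in \cite{CD,Be22} depend on a global exploration of the map.

We make these choices with independent fair coins. On the sphere, this gives a second exploration of a uniform quadrangulation, and comparing it with the classical one shows that the coins are invisible in the limit. The comparison uses an argument of Le Gall \cite[Section 8]{LG13}: two ordered pseudo-metrics with the same two-point function are equal. On a general surface, independence lets us copy small regions of $Q_n$ exactly into planar maps of this second kind. The copying fails only near finitely many geodesics, which are handled by a variant of the cutting argument of \cite{BM2}. The only deep input is the theory of the Brownian sphere.

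\medskip
\noindent{\bf Organization of this paper:}
The limit space is constructed in Section \ref{sec:constr}, and the results are stated in Section \ref{sec:results}. Section \ref{sec:notation} fixes the notation for maps, and Section \ref{sec:proofs} contains the proofs. Some further questions are collected in Section \ref{sec:discussion}. A counting argument along standard lines is deferred to Appendix \ref{sec:app}.

\medskip
\noindent{\bf Convention about metric spaces:}
A map is viewed as its vertex set, with the graph distance and the uniform probability measure. Convergence of spaces refers to the pointed Gromov--Hausdorff--Prokhorov (GHP) topology; see \cite[Section 6]{Mi09} for the GHP distance. Throughout, $\gamma_n=(8n/9)^{1/4}$.

\section{Constructions of the spaces}\label{sec:constr}

\subsection{Pieces and the Brownian sphere}

A \emph{piece} $f$ consists of a circle $\T_f$, two points of $\T_f$ called \emph{marks}, and two continuous functions $C_f,Z_f$ on $\T_f$. We write $s\sim_ft$ if $d_{C_f}(s,t)=0$, and we require $\sim_f$ to be horizontal for $Z_f$. Put $D_f=D_{Z_f,\sim_f}$. The marks cut $\T_f$ into two arcs, the left and right \emph{sides} of $f$. We normalize pieces by placing the first mark at time $0$, subtracting $Z_f(0)$ from $Z_f$, and replacing $C_f$ by $d_{C_f}(0,\cdot)$. These operations only rotate $\sim_f$ and $D_f$.

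Let $\mathbf P$ be the law of the following piece. The length $\sigma$ of $\T_f$ is uniform in $(0,1)$, and $C_f$ is a Brownian excursion of duration $\sigma$. Given $C_f$, the process $Z_f$ is centered Gaussian and $Z_f(s)-Z_f(t)$ has variance $d_{C_f}(s,t)$. The marks are independent and uniform. Under $\mathbf P$, the quotient of $(\T_f,D_f)$ is the Brownian sphere of volume $\sigma$. The following facts hold almost surely; see \cite[Theorems 3.4 and 6.1]{LG07}, \cite[Section 3]{LGP}, \cite{LGW} and \cite[Corollary 6.2]{LG10}.
\begin{itemize}
\item[\bf (B.1)] $D_f(s,t)=0$ if and only if $s\sim_ft$ or $d_{Z_f}(s,t)=0$.
\item[\bf (B.2)] The local minima of $Z_f$ are distinct. The classes of $\sim_f$ and of $\{d_{Z_f}=0\}$ have at most three points. A time at which $Z_f$ has a one-sided local minimum is alone in its $\sim_f$ class.
\item[\bf (B.3)] Each mark is alone in its $\sim_f$ class, and $Z_f$ has no one-sided local minimum there.
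\item[\bf (B.4)] Every ball of positive radius for $D_f$ has Hausdorff dimension $4$.
\end{itemize}

We also need pieces in which the tree distance and the label difference between the marks are prescribed.

\begin{constr}[The law $\mathbf P_{\sigma,\lambda,x}$]\label{constr:piece}
Fix $\sigma,\lambda>0$ and $x\in\R$.
\begin{enumerate}
\item[(a)] Let $Y$ be a Brownian motion started at $2\lambda$ and conditioned to first hit $0$ at time $\sigma$. Let $\underline Y$ be its running minimum, and put $H=\lambda-|\lambda-\underline Y|$.
\item[(b)] Given $Y$, let $W$ be the continuous centered Gaussian process with covariance $\min_{[s,t]}(Y-\underline Y)$. Let $\beta$ be an independent Brownian bridge from $0$ to $x$ of duration $\lambda$.
\item[(c)] On $\T_f=\R/\sigma\mathbb Z$ put $C_f=Y-\underline Y+H$ and $Z_f=W+\beta\circ H$. The marks are $0$ and the hitting time of $\lambda$ by $Y$.
\end{enumerate}
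\end{constr}

In words, a segment of length $\lambda$, the \emph{spine}, carries the labels $\beta$, and a labeled Brownian forest of mass $\sigma$ is grafted along its two sides.

\subsection{Construction of the Brownian surface}

From now on $S$ is a closed connected surface, orientable or not, with Euler characteristic $\chi\le1$. A \emph{scheme} is a rooted map on $S$ with one face, in which every vertex other than the root vertex $o$ has degree at least $3$. There are finitely many schemes. Let $\fS$ be the set of those in which $o$ has degree $1$ and all other vertices have degree $3$. By Euler's formula, these are the schemes with the most edges, namely $5-3\chi$.

Insert a midpoint in every edge of a scheme. We call the vertices and midpoints \emph{nodes}, and the resulting edges \emph{segments}. For every scheme we fix once and for all a direction on each edge, and a local orientation of $S$ along each segment and at each node. A segment $f$ then has a first node $f^-$, a last node $f^+$, a left side and a right side. Put
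\[
p_\lambda(x)=\frac{e^{-x^2/(2\lambda)}}{\sqrt{2\pi\lambda}},\qquad q_a(\sigma)=\frac{a\,e^{-a^2/(2\sigma)}}{\sqrt{2\pi\sigma^3}} .
\]

\begin{constr}[The space $\cX_S$]\label{constr:X}
\leavevmode
\begin{enumerate}
\item[(a)] Sample a scheme $\fs\in\fS$, positive masses $\sigma_f$ and lengths $\lambda_f$ indexed by its segments, and real labels $z_v$ indexed by its nodes. They are subject to $\sum_f\sigma_f=1$, to $z_o=0$, and to $\lambda_f=\lambda_{f'}$ when $f,f'$ are the two halves of an edge. Their joint density is proportional to
\begin{equation}\label{eq:density}
\prod_fq_{2\lambda_f}(\sigma_f)\,p_{\lambda_f}(z_{f^+}-z_{f^-}).
\end{equation}
\item[(b)] Given these, sample independent pieces, one for each segment $f$ and also denoted by $f$, with laws $\mathbf P_{\sigma_f,\lambda_f,z_{f^+}-z_{f^-}}$.
\item[(c)] The face of $\fs$ is a polygon bounded by the sides of the segments. Replace each of these by the corresponding side of $\T_f$, with the first mark at $f^-$ and the second at $f^+$. This gives a circle $\T$ of length $1$. The points where two consecutive sides meet are the \emph{junctions}. Define $Z$ on $\T$ to be $z_{f^-}+Z_f$ on the sides of $f$.
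\item[(d)] Let $\approx$ be generated by the relations $\sim_f$ and by the identification of junctions that lie at the same node. Put $D=D_{Z,\approx}$. Then $\cX_S$ is the quotient of $(\T,D)$, with the image of Lebesgue measure, pointed at the minimum of $Z$.
\end{enumerate}
\end{constr}

We show in Appendix \ref{sec:app} that \eqref{eq:density} is integrable, and in Section \ref{sec:proof-main} that the law of each piece is absolutely continuous with respect to $\mathbf P$. So (B.1)--(B.4) hold for all the pieces.

\section{Main results}\label{sec:results}

Let $v_*$ be a uniformly chosen vertex of $Q_n$.

\begin{thm}\label{thm:main}
For every closed connected surface $S$ other than the sphere, the space $Q_n$, pointed at $v_*$ and with distances divided by $\gamma_n$, converges in distribution to $\cX_S$ for the pointed GHP topology.
\end{thm}

For orientable $S$ the convergence is due to Bettinelli and Miermont \cite{BM2}. The proof below does not distinguish between the two cases. An immediate consequence is the convergence of statistics that do not depend only on distances to one vertex.

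\begin{cor}
After division by $\gamma_n$, the diameter of $Q_n$ and the matrix of distances between $k$ independent uniform vertices converge in distribution, for each fixed $k$.
\end{cor}

The next theorem shows that the limit retains the topology of $S$. For orientable $S$, the topology and the dimension were found in \cite{Be10,Be12}.

\begin{thm}\label{thm:top}
Almost surely, $\cX_S$ is homeomorphic to $S$ and has Hausdorff dimension $4$. Outside a finite union of geodesics, every point of $\cX_S$ has a neighborhood isometric to a ball in one of the spheres $(\T_f,D_f)$.
\end{thm}

\section{Notation and conventions}\label{sec:notation}

A map on $S$ is a graph embedded so that its faces are discs, considered up to all homeomorphisms of $S$. A \emph{flag} is an edge together with one of its ends and one of its sides, or equivalently a corner with a local orientation. Maps are rooted at flags. A quadrangulation of $S$ with $n$ faces has $n+\chi$ vertices.

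A \emph{labeled unicellular map} $U$ is a map with one face and with integer labels $\ell$ on its vertices, differing by at most $1$ along each edge. Labels are defined up to an additive constant, and we normalize their minimum to be $1$. If $U$ has $n$ edges, then its face is a polygon with $2n$ corners, and each corner carries the label of its vertex. We place the corners at equal spacings on a circle, and we extend functions of corners by linear interpolation. In particular $d_\ell$ is defined on pairs of corners.

For $i\ge1$, an \emph{arch of level $i$} is a maximal cyclic interval of corners with labels greater than $i$. It is joined by two sides of the polygon, its \emph{ends}, to corners of label $i$, its \emph{feet}. Each side of an edge with labels $i,i+1$ is an end of exactly one arch of level $i$. If we connect two ends whenever they are the two sides of one edge, the arches are arranged in cycles. Following \cite{Be22}, we call these cycles \emph{level loops}. An \emph{orientation} of a level loop selects one end of each of its arches, the \emph{exit}, in such a way that each edge on the loop has exactly one side selected. Every level loop has exactly two orientations.

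On the sphere, $U$ is a plane tree. A level loop then consists of the arches belonging to one connected component of $\{\ell>i\}$, taken in contour order. Its two orientations send all these arches clockwise, or all counterclockwise.

A \emph{doubly rooted tree} is a labeled plane tree with an ordered pair of distinct vertices. The path between them is its \emph{spine}. At each end of the spine we mark one of the two corners adjacent to the spine, according to a fixed convention. To \emph{rescale} a tree, we give each contour step the duration $1/(2n)$, and we divide heights by $\sqrt{2n}$ and labels by $\gamma_n$. A rescaled doubly rooted tree is a piece, with its contour function as $C_f$. Pieces are said to converge when their durations and marks converge and their two functions converge uniformly.

\section{Proofs}\label{sec:proofs}

\subsection{Exploration of maps}

In this subsection the sphere is allowed as well. Let $U$ be a labeled unicellular map, and let $\omega$ be a choice of orientation for each of its level loops. Add a vertex $v_*$ of label $0$ inside the face, and join it to every corner of label $1$. For each arch of level $i$, join all its corners of label $i+1$ to the foot at its exit. Finally, erase the edges of $U$. We call the new edges \emph{chords}, and the resulting graph the \emph{closure} of $(U,\omega)$. On the sphere, with all loops oriented in the same direction, this is the Cori--Vauquelin--Schaeffer construction.

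We say that $\omega$ is \emph{fair} if, given $U$, the orientations of the loops are independent and uniform. From \cite{CD} we use only the following enumerative consequence of their bijection: \emph{on any closed surface, the number of rooted bipartite quadrangulations with $n$ faces and a distinguished vertex is twice the number of rooted labeled unicellular maps with $n$ edges.}

\begin{prop}\label{prop:closure}
The closure $Q$ of $(U,\omega)$ is a bipartite quadrangulation in which $\ell$ is the distance to $v_*$. If $c,c'$ are corners of $U$ at the vertices $u,u'$, then
\begin{equation}\label{eq:upper}
d_Q(u,u')\le d_\ell(c,c')+2.
\end{equation}
If $U$ is uniform among rooted labeled unicellular maps with $n$ edges and $\omega$ is fair, then $(Q,v_*)$ has the law of $(Q_n,v_*)$, once the roots are forgotten.
\end{prop}

\begin{proof}
The chords of an arch share an endpoint, and every arch of the next level inside it lies between two consecutive ones. So the chords can be drawn without crossings. They cut the polygon into $2n$ regions, one along each side. A side with equal labels bounds a triangle, and an exit bounds a digon.

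Consider the other end of an arch of level $i$. The two feet are consecutive corners of label $i$ in one arch of level $i-1$, or both have label $1$. In either case their chords lead to the same point. So this end bounds a quadrilateral, whose other sides are these two chords and the outermost chord of the arch. Erasing an edge of $U$ therefore merges two triangles, or a digon and a quadrilateral. Hence $Q$ is a quadrangulation. Labels change by one along each chord, and each vertex other than $v_*$ has a chord going down. So $Q$ is bipartite and $\ell=d_Q(v_*,\cdot)$.

Let $k$ be the minimal label on an arc from $c$ to $c'$. If $k>1$, then both corners lie in one arch of level $k-1$. Following chords downwards from either corner, we stay in this arch until we reach label $k$, and then step to its exit foot. If $k=1$, both paths reach $v_*$. This proves \eqref{eq:upper}.

For the last statement, we read the level loops from a pointed bipartite quadrangulation. Its faces have labels $(i,i+1,i,i+1)$ or $(i-1,i,i+1,i)$. In a face of the first type, draw two curves between midpoints of edges, cutting off the two lower corners. In a face of the second type, cut off the lowest and the highest corner. We obtain disjoint closed curves. Discard the one that surrounds $v_*$.

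If the quadrangulation is a closure, the description of the regions above shows that each curve crosses the chords of an arch in order, enters the digon at its exit, and continues with the next arch on the same level loop. So the curves correspond bijectively to the level loops, and $\omega$ orients them. Moreover, $(U,\omega)$ can be recovered from the oriented curves. In a face of the first type, the edge of $U$ joins the two higher corners. In a face of the second type, it is parallel to the edge through which the upper curve enters.

Root $Q$ at the upper end of the chord issued from the root corner of $U$, with the same local orientation. We have obtained an injection from rooted pairs $(U,\omega)$ into rooted pointed quadrangulations with oriented curves whose root vertex is the upper end of the root edge. It preserves the number $N$ of loops. Give weight $2^{-N}$ to every object on both sides. The total weights are the number of rooted maps $U$, and half the number of rooted pointed quadrangulations. They are equal by \cite{CD}, so the injection is a weight-preserving bijection. Since the number of vertices of $Q$ is constant, the claim follows.
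\end{proof}

Let $U_n$ be uniform with $n$ edges on $S$, where again $\chi\le1$. Let $\omega_n$ be fair, and realize $Q_n$ as the closure. We cut $U_n$ into trees by the method of \cite{CMS}. Choose a uniform vertex $o$. Repeatedly delete the leaves other than $o$, and then erase the vertices of degree $2$ other than $o$. Rooting the result at a uniform flag at $o$ gives a scheme $\fs_n$.

Each edge of $\fs_n$ is a path in $U_n$, say of length $L$. We restrict attention to the case where $L\ge2$ for every edge, and we take the $\lfloor L/2\rfloor$-th vertex of the path as the midpoint. At each node, the trees hanging in an angular sector between two segments are assigned to the segment that follows this sector in the local orientation. Each segment $f$, with the trees hanging from it and those assigned to it, is then a doubly rooted tree $F_f$.

The two marked corners cut the contour of $F_f$ into two sides. The polygon of $U_n$ is the concatenation of all these sides, exactly as in Construction \ref{constr:X}(c). The corners at which consecutive sides meet are again called junctions.

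\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof-main}

We need three ingredients. The first describes the trees $F_f$. Let $\mathbf R_n$ be the law of a uniform doubly rooted tree whose number of edges is uniform in $\{1,\dots,n\}$.

\begin{prop}\label{prop:pieces}
\leavevmode
\begin{enumerate}
\item[(i)] With probability tending to one, $\fs_n\in\fS$ and all its edges have length at least $2$. The scheme, the rescaled trees $F_f$ and the rescaled labels along their spines converge jointly in law to the scheme, the pieces and the bridges of Construction \ref{constr:X}.
\item[(ii)] For every $\eps>0$ there is $K$ such that, for all large $n$, all $\fs\in\fS$, all segments $f$ of $\fs$ and all sets $A$,
\[
\pr(\fs_n=\fs,\ F_f\in A)\le K\,\mathbf R_n(A)+\eps .
\]
\end{enumerate}
\end{prop}

The second ingredient concerns the sphere. A doubly rooted tree is a labeled unicellular map of the sphere, so it has closures of its own.

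\begin{prop}\label{prop:planar}
Let $F$ have law $\mathbf R_n$. Let $d^F$ be the graph distance in its closure for a fair orientation, viewed as a function of two corners. Then the rescaled tree $F$ and $d^F/\gamma_n$ converge jointly in law to $(f,D_f)$ under $\mathbf P$, for the uniform topology.
\end{prop}

The third ingredient compares $Q_n$ with these planar closures. Fix $F=F_f$, and keep on it the labels of $U_n$. Let $x^-,x^+$ be the ends of its spine. Let $a_f$ be the smallest label on the spine, and let $x$ be the first spine vertex with this label. Choose a corner at $x$ on each side of $F$, and call these the \emph{bottom corners}.

The marks and the bottom corners cut the contour of $F$ into four \emph{quarters}. For $h\in\{-,+\}$ and $\varsigma\in\{\text{left},\text{right}\}$, the quarter $(h,\varsigma)$ runs along the side $\varsigma$ between $x^h$ and $x$. Every quarter is also an interval of the polygon of $U_n$. An arch of $U_n$ is \emph{inside} a quarter if it is contained in it and contains neither of its two extreme corners. Such an arch is an arch of $F$ as well.

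\begin{lem}\label{lem:coupling}
For each $(h,\varsigma)$ there is a random orientation of the level loops of the plane tree $F$ with the following properties.
\begin{enumerate}
\item[(i)] Given $U_n$ and its decomposition into trees, it is fair.
\item[(ii)] It selects the same exit as $\omega_n$ for every arch inside the quarter $(h,\varsigma)$, and for every arch of level at least $a_f$ inside the other quarter with index $h$.
\end{enumerate}
\end{lem}

These three statements are proved in Appendix \ref{sec:app}, Section \ref{sec:planar} and Section \ref{sec:coupling}. We also use two deterministic lemmas.

\begin{lem}\label{lem:upper}
Consider labeled unicellular maps with arbitrary orientations of their loops, and suppose that the rescaled labels around their polygons converge uniformly to a function $Z$. Then the rescaled distances in the closures are relatively compact for the uniform topology, and every limit $D'$ is a pseudo-metric with $D'\le d_Z$.

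Suppose in addition that these maps are doubly rooted trees, or have trees $F_f$ in their decompositions, converging to a piece $f$ that satisfies {\upshape(B.2)} and {\upshape(B.3)}. Then $D'(s,t)=0$ whenever $s\sim_ft$.
\end{lem}

\begin{proof}
The first part follows from \eqref{eq:upper} and the triangle inequality. For the second, let $s<t$ be equivalent. Since classes are finite, we may assume that $C_f>C_f(s)$ on $(s,t)$. Take $s<s'<t'<t$, and a height strictly between $C_f(s)$ and $\min_{[s',t']}C_f$. For large $n$, the excursion of the discrete contour above this height that contains $[s',t']$ starts in $[s,s']$ and finishes in $[t',t]$. Its two extremities are corners of the same vertex. So $D'$ vanishes at some point of $[s,s']\times[t',t]$. Let $s'\downarrow s$ and $t'\uparrow t$.
\end{proof}

In the setting of Construction \ref{constr:X}, define for $b\in\T$
\[
\Gamma_b=\big\{r\in\T:\ Z(r)=\min\nolimits_AZ\text{ for some arc $A$ joining $r$ and $b$}\big\}.
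\]
This set is closed. Let $\Gamma_J$ be the union of the sets $\Gamma_b$ over all junctions $b$.

\begin{lem}\label{lem:chains}
Assume that every piece satisfies {\upshape(B.3)}.
\begin{enumerate}
\item[(a)] If $r,r'\in\Gamma_b$, then $d_Z(r,r')=D(r,r')=|Z(r)-Z(r')|$. So the image of $\Gamma_b$ in $\cX_S$ is a geodesic from $b$ to the base point.
\item[(b)] Every chain on $\T$ can be refined, at the same cost, so that each step either has both endpoints in $\Gamma_J$, or is a link within one side of a piece, or is an identification within one piece.
\item[(c)] Let $s$ lie on a side of $f$. If $D(s,t)<D(s,\Gamma_J)$, then $t$ lies on a side of $f$ and $D_f(s,t)\le D(s,t)$. If $t$ lies on a side of $f$ and $D_f(s,t)<D(s,\Gamma_J)$, then $D(s,t)\le D_f(s,t)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The union of the two arcs joining $r$ and $r'$ to $b$ contains an arc from $r$ to $r'$, on which the minimum of $Z$ is $\min(Z(r),Z(r'))$. Now use \eqref{eq:basic}.

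(b) Consider a link from $p$ to $p'$ whose arc contains junctions, the first being $b$ and the last $b'$. Let $r$ minimize $Z$ on the part from $p$ to $b$, and let $r'$ minimize $Z$ on the part from $b'$ to $p'$. Then $r,r'\in\Gamma_J$, and the costs of the links $p\to r$, $r\to r'$ and $r'\to p'$ add up to the original cost. By (B.3), an identification is either within one piece or between two junctions.

(c) A refined chain from $s$ of cost less than $D(s,\Gamma_J)$ avoids $\Gamma_J$, so it is a chain on $\T_f$. This gives the first claim. For the second, take a chain on $\T_f$ from $s$ to $t$ of cost less than $D(s,\Gamma_J)$. Until it first uses an arc containing a mark, it is a chain on $\T$. If it used such an arc, we could stop at the minimum of $Z$ on the part of this arc before its first mark. This would give a chain from $s$ to $\Gamma_J$ of no greater cost, which is impossible. So the whole chain is a chain on $\T$.
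\end{proof}

\noindent{\bf Completing the proof of Theorem \ref{thm:main}:}
For each segment $f$ and each $(h,\varsigma)$, let $d_n^{f,h,\varsigma}$ be the rescaled distance in the closure of $F_f$ for the orientation of Lemma \ref{lem:coupling}. Combine Proposition \ref{prop:pieces}(ii), Lemma \ref{lem:coupling}(i) and Proposition \ref{prop:planar}. They show that the pair formed by the rescaled tree $F_f$ and $d_n^{f,h,\varsigma}$ is tight, and that each of its limit laws is absolutely continuous with respect to the law of $(f,D_f)$ under $\mathbf P$. In particular, the limiting pieces satisfy (B.1)--(B.4), and the limiting distance is $D_f$ almost surely.

From any subsequence, we can therefore extract a further one along which, by Skorokhod's representation, the following hold almost surely:
\begin{itemize}
\item the convergences in Proposition \ref{prop:pieces}(i);
\item $d_n^{f,h,\varsigma}\to D_f$ uniformly, for all $f,h,\varsigma$;
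\item the positions of the junctions and the bottom corners converge to the points of a finite set $B\subset\T$.
\end{itemize}
We call junctions and bottom corners \emph{special}. Fix a realization, and let $d_n$ be the rescaled distance in $Q_n$, viewed as a function on $\T^2$. We will show that $d_n\to D$ uniformly. All lengths and labels below are rescaled.

By Lemma \ref{lem:upper}, every subsequential limit of $d_n$ is a pseudo-metric that is bounded by $d_Z$ and vanishes on $\approx$. Hence it is at most $D$. Only the lower bound remains.

It is convenient to regard the corners of minimal label as corners of $v_*$ too. If two sequences of corners belong to equal or adjacent vertices of $Q_n$ and converge to $s$ and $t$, then
\begin{equation}\label{eq:adjacent}
D(s,t)=0.
\end{equation}
Indeed, corners at the same vertex of $U_n$ converge to points related by $\approx$. The two corners at the ends of a chord, or two corners of $v_*$, converge to points at $d_Z$-distance zero.

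Fix $\delta>0$. A vertex is \emph{near} $b\in B$ if one of its corners has a position $t$ with $D(t,\Gamma_b)<\delta$. It is \emph{free} if it is near no point of $B$.

\smallskip
\noindent\emph{Step 1: free paths stay in two quarters.}
Consider a foot of an arch that contains a special corner. Its label is the minimum on an arc joining it to that corner. The same is true of the special corner itself, and of any corner of minimal label. All limits of such corners lie in $\bigcup_{b\in B}\Gamma_b$. So for large $n$ none of them belongs to a free vertex.

Consequently, a free vertex is not $v_*$ and carries no special corner. All its corners lie in the two quarters with one index $h$ of one tree $F_f$, and they lie in a single quarter unless the vertex is on the spine. Also, a chord between two free vertices comes from an arch inside a quarter. A path of free vertices therefore uses only arches inside the two quarters with a given $f$ and $h$. If it avoids the spine, it uses only one of these quarters.

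\smallskip
\noindent\emph{Step 2: short free paths are planar.}
There is $\eta\in(0,\delta)$ such that, for large $n$, every free spine vertex of every $F_f$ has label greater than $a_f+\eta$. Otherwise we could find free spine vertices whose labels converge to the minimum of the bridge on the limiting spine. This minimum is attained at a single point. So the corners of these vertices would accumulate at points that are $\sim_f$-equivalent to limits of bottom corners, which contradicts freeness.

Take a path of free vertices of length at most $\eta$. If it avoids the spine, it uses a single quarter $(h,\varsigma)$. If it meets the spine, all its labels exceed $a_f$, so all its arches have level at least $a_f$. In both cases, Lemma \ref{lem:coupling}(ii) shows that it is also a path in one of the four planar closures of $F_f$.

Now suppose that the lengths of a sequence of such paths converge to $l$, and that corners at their endpoints converge to $s$ and $t$. Along a subsequence they lie in the same planar closure, so
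\[
D_f(s,t)\le l\le\eta<\delta\le D(s,\Gamma_J).
\]
Lemma \ref{lem:chains}(c) then gives
\begin{equation}\label{eq:short}
D(s,t)\le l .
\end{equation}

\smallskip
\noindent\emph{Step 3: the lower bound.}
Let $s,t\in\T$, and take geodesics of $Q_n$ between vertices with corners converging to $s$ and $t$. Their lengths are bounded, by \eqref{eq:upper}. Travel along such a geodesic by two kinds of moves, each followed by one further edge if the end has not been reached.
\begin{itemize}
\item From a vertex near some $b\in B$, jump to the last vertex of the geodesic that is near $b$.
\item From a free vertex, advance through free vertices as far as possible, but by a length of at most $\eta$.
\end{itemize}
Each $b$ is used for at most one jump, so the number of moves is bounded. Pass to a subsequence along which the pattern of moves is constant, and along which their lengths and the relevant corners converge.

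By \eqref{eq:adjacent}, single edges and changes of corner at a vertex contribute nothing to $D$ in the limit. By \eqref{eq:short}, a move through free vertices contributes at most its length. Consider a jump of limiting length $l$ from $p$ to $p'$. Choose $r,r'\in\Gamma_b$ with $D(p,r)\le\delta$ and $D(p',r')\le\delta$. By Lemma \ref{lem:chains}(a) and \eqref{eq:basic},
\[
D(p,p')\le2\delta+|Z(r)-Z(r')|\le4\delta+|Z(p)-Z(p')|\le4\delta+l,
\]
where the last step holds because labels are distances to $v_*$. Summing over the moves, we get $D(s,t)\le\liminf_nd_n(s,t)+4\delta\,\#B$. Since $\delta$ is arbitrary, every subsequential limit of $d_n$ equals $D$. Thus $d_n\to D$ uniformly.

\smallskip
\noindent\emph{Step 4: the measure.}
Represent each vertex of $U_n$ by its first corner in the contour of a tree $F_f$ that contains it. After $j$ contour steps, a tree has shown $1+(j+\text{current height})/2$ vertices. So the empirical measure of the representatives converges to Lebesgue measure on $\T$. The vertex $v_*$ is adjacent to the corners of minimal label. Together with $d_n\to D$ and the continuity of $D$, this gives convergence to $\cX_S$ in the pointed GHP topology. The law of the limit does not depend on the subsequence, and the theorem follows.
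\qed

\subsection{Proof of Proposition \ref{prop:planar}}\label{sec:planar}

By scaling, it suffices to treat a uniform doubly rooted tree with exactly $n$ edges. Once the spine is forgotten, this is a uniform labeled plane tree. Read its contour from a uniform corner. The rescaled contour and label functions converge to a pair $(C_f,Z_f)$ as in the definition of $\mathbf P$, with $\sigma=1$ \cite{CS}. By the count in Step 4 above, independent uniform vertices are represented in the limit by independent uniform times. This applies in particular to the marks.

We now close the same tree in two ways. Orienting all loops clockwise gives a uniform quadrangulation of the sphere. The theorem of Le Gall \cite{LG13} and Miermont \cite{Mi13} states that its rescaled distance function converges, jointly with the contour and label functions, to $D_f$. Orienting the loops fairly also gives a uniform quadrangulation of the sphere, by Proposition \ref{prop:closure}. Let $D'$ be a joint subsequential limit of its rescaled distance function. By Lemma \ref{lem:upper} and the maximality of $D_f$, we have $D'\le D_f$.

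The distance between two independent uniform vertices has the same law in the two closures. So if $\xi,\xi'$ are independent uniform times, then $D'(\xi,\xi')$ and $D_f(\xi,\xi')$ have the same law. As they are ordered, they are almost surely equal. By continuity, $D'=D_f$.
\qed

\subsection{Proof of Lemma \ref{lem:coupling}}\label{sec:coupling}

Call an arch of $F$ \emph{ordinary} if it contains neither marked corner. It then lies on one side of $F$ and is an arch of $U_n$. Two ordinary arches that are connected across an edge in $F$ are connected in the same way in $U_n$. So any run of consecutive ordinary arches on a loop of $F$ is part of one loop of $U_n$. If the run is nonempty, $\omega_n$ orients it, and this extends uniquely to an orientation of the loop of $F$. The two orientations of the loop of $U_n$ give the two orientations of the loop of $F$.

Fix a level $i$. A loop of $F$ at this level corresponds to a component of $\{\ell>i\}$ in $F$. We distinguish four cases.
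\begin{enumerate}
\item The component contains neither $x^-$ nor $x^+$. All its arches are ordinary, so the loop is a complete loop of $U_n$. We keep its orientation.
\item The component contains $x^h$ but not the other end of the spine. Exactly one arch is not ordinary, and the others form a single run. We copy the orientation of this run.
\item The component contains both ends of the spine, which happens exactly when $i<a_f$. Since the loop visits its arches in contour order, its ordinary arches on the side $\varsigma$ form a single run. We copy the orientation of this run.
\item The component contains only the other end of the spine. We toss a new coin.
\end{enumerate}
If the run in case 2 or 3 is empty, we also toss a new coin.

At each level, at most one loop falls under case 2 or case 3. The loop of $U_n$ from which it takes its orientation is not one of the complete loops in case 1. Hence different loops of $F$ use different coins, which proves (i).

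For (ii), consider an arch inside a quarter with index $h$. The path in $F$ from any of its vertices to the other end of the spine passes through $x$. If its component contains that end, then it contains $x$, so $i<a_f$ and we are in case 3. Thus case 4 never occurs, and case 3 occurs only at levels below $a_f$. The exit has been copied in cases 1 and 2, and it has been copied in case 3 if the arch is on the side $\varsigma$.
\qed

\subsection{Proof of Theorem \ref{thm:top}}

We first identify the zero set of $D$. We then realize it as a decomposition of $S$, in the way Le Gall and Paulin \cite{LGP} did for the sphere.

Write $s\,\mathcal R\,t$ if $s\approx t$ or $d_Z(s,t)=0$. This relation is closed. A point whose class for $\{d_Z=0\}$ is not a singleton is a one-sided local minimum of $Z$. By (B.3) it is not a junction, and by (B.2) it is alone in its $\approx$ class. So $\mathcal R$ is an equivalence relation.

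\begin{lem}\label{lem:zero}
Almost surely, for all $s,t\in\T$, we have $D(s,t)=0$ if and only if $s\,\mathcal R\,t$.
\end{lem}

\begin{proof}
Only the direct implication needs a proof. Let
\[
\Sigma_0=\{s\}\cup\{r\in\Gamma_J:Z(r)=Z(s)\}.
\]
This set is finite. Indeed, as we move away from a junction in either direction, the points where $Z$ and its running minimum both equal $Z(s)$ are local minima of $Z$, except for the first and the last. Each piece has at most one local minimum with a given value. Let $\Sigma$ be the set of points at $D_f$-distance zero from a point of $\Sigma_0$, for some piece $f$. By (B.1) and (B.2), $\Sigma$ is finite too.

Take a chain from $s$ to $t$ of cost at most $\eps$, refined as in Lemma \ref{lem:chains}(b). All its labels are within $\eps$ of $Z(s)$. For a point $p$ of the chain, let $r$ be the last point of the chain up to $p$ that lies in $\Gamma_J$, or $r=s$ if there is none. The chain stays in one piece $f$ between $r$ and $p$, so $D_f(r,p)\le\eps$. By compactness, as $\eps\to0$, first $r$ and then $p$ are within $o(1)$ of $\Sigma$ on the circle, uniformly over the chain. In particular $t\in\Sigma$.

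Any limit of steps whose cost tends to zero is a pair related by $\mathcal R$. Since $\Sigma$ is finite, it follows that for small $\eps$ the points of $\Sigma$ closest to two consecutive points of the chain are related by $\mathcal R$. By transitivity, $s\,\mathcal R\,t$.
\end{proof}

As $D$ is continuous, $\cX_S$ is homeomorphic to $\T/\mathcal R$.

We next recall that, for a continuous function $g$ on the unit circle, the convex hulls of the classes of $\{d_g=0\}$ partition the closed disc. They are disjoint because two interlacing classes coincide. To see that they cover, take $y$ in the open disc. Let $c$ be the largest number such that $y$ lies in the convex hull of a component $A$ of $\{g\ge c\}$. This hull consists of the hull of the class $A\cap\{g=c\}$, and of the caps cut off by the open arcs of $A$ on which $g>c$. If $y$ were strictly inside a cap, $c$ could be increased. So $y$ lies in the hull of the class.

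Thicken each segment $f$ of the scheme into a digon. This presents $S$ as a union of closed discs: one disc with boundary $\T$, and one disc with boundary $\T_f$ for each $f$. They are glued along the sides and meet at the nodes. Partition the first disc using $g=Z$, and the disc of $f$ using $g=C_f$.

By (B.2) and (B.3), the hulls that are not single points avoid the nodes, and two such hulls from different discs are disjoint. Together with the remaining points, they form a partition $\mathcal G$ of $S$ into points, arcs and closed discs. The associated equivalence relation is closed, because within each disc a limit of hulls is contained in a hull.

Moore's theorem for surfaces \cite[Section 25]{Da} states that the quotient of a closed surface by an upper semicontinuous decomposition into cell-like sets is homeomorphic to the surface. So $S/\mathcal G$ is homeomorphic to $S$. The natural map $\T\to S/\mathcal G$ is continuous and onto, and its fibers are the classes of $\mathcal R$. Hence $\cX_S$ is homeomorphic to $S$.

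Finally, the image of $\Gamma_J$ is a finite union of geodesics by Lemma \ref{lem:chains}(a). It has Hausdorff dimension at most $1$, so it is not the whole surface. Let $s$ lie on a side of $f$, with $\rho=D(s,\Gamma_J)>0$. By Lemma \ref{lem:chains}(c), the open balls of radius $\rho/4$ around $s$ for $D$ and for $D_f$ coincide, and $D=D_f$ on this ball. Countably many such balls cover the complement of the geodesics. By (B.4), $\cX_S$ has Hausdorff dimension $4$.
\qed

\section{Discussion}\label{sec:discussion}

Theorem \ref{thm:main} concerns closed surfaces and quadrangulations. The results of \cite{BM2} also allow boundaries, and we have not treated non-orientable surfaces with boundary. The encoding would have additional faces, and Proposition \ref{prop:planar} would have to be complemented by a similar statement for Brownian disks.

The bijection of \cite{Be22} applies to maps with other face degrees. It is natural to expect that uniform $2p$-angulations and uniform general maps of $S$ also converge to $\cX_S$, up to a constant factor. For the present argument, one would need a version of Proposition \ref{prop:closure} with independent coins, and convergence of the corresponding pieces.

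Our proof that the coins do not matter in the limit is indirect, since it relies on an equality in law. We do not know whether the closures of $U_n$ converge to $\cX_S$ uniformly over \emph{all} orientations of the level loops. This would follow if the graph in which every corner is joined to both feet of its arch had the same scaling limit.

\appendix
\section{}\label{sec:app}

We prove Proposition \ref{prop:pieces}. The computation does not depend on how the edges of the scheme are twisted, and it follows the pattern of \cite{CMS,Mi09,Be10,CD}.

Let $N(m,L,\Delta)$ be the number of doubly rooted trees with $m$ edges, spine length $L$, and label difference $\Delta$ between the ends of the spine. Such a tree is a forest of $2L$ trees with $m-L$ edges, grafted on the spine. If $(X_j)$ is a random walk with steps uniform in $\{-1,0,1\}$, then
\[
N(m,L,\Delta)=\frac Lm\binom{2m}{m+L}3^m\,\pr(X_L=\Delta).
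\]
Write $\sigma=m/n$, $\lambda=L/\sqrt{2n}$ and $x=\Delta/\gamma_n$. By Stirling's formula and the local limit theorem, there is a constant $c>0$ such that
\begin{equation}\label{eq:llt}
N(m,L,\Delta)\sim c\,12^mn^{-5/4}\,q_{2\lambda}(\sigma)\,p_\lambda(x),
\end{equation}
uniformly on compact subsets of $(0,\infty)^2\times\R$. We also have $\binom{2m}{m+L}\le K4^mm^{-1/2}e^{-L^2/(Km)}$ and $\pr(X_L=\Delta)\le KL^{-1/2}$ for some $K$. Hence, after increasing $K$,
\begin{equation}\label{eq:bounds}
\sum_{L,\Delta}N(m,L,\Delta)\le K12^mm^{-1/2},\qquad\sum_L\max_\Delta N(m,L,\Delta)\le K12^mm^{-3/4}.
\end{equation}

First leave the edges of the scheme undivided. Then $(U_n,o)$, with the root of its scheme, is described by a scheme and one doubly rooted tree for each edge. The sizes add up to $n$, and the label differences are the increments of an integer function on the vertices of the scheme. Each such configuration has probability proportional to $1/\deg(o)$, which equals $1$ on $\fS$. Given the parameters $(m,L,\Delta)$ of all the edges, the trees are independent and uniform.

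Consider a scheme with $k$ edges, and choose a spanning tree. It misses $2-\chi$ edges, and the label differences on the spanning tree determine all the others. Apply the first bound in \eqref{eq:bounds} on the spanning tree and the second on the other edges. The exponents $1/2$ and $3/4$ are less than $1$, so summing over the sizes bounds the total weight by
\begin{equation}\label{eq:order}
O\big(12^nn^{k/2-1-(2-\chi)/4}\big).
\end{equation}
The same computation shows that the terms in which some $\sigma$ is at most $\eps$ make up a vanishing fraction of \eqref{eq:order} as $\eps\to0$. When all sizes are of order $n$, the Gaussian tails in $L$ and $\Delta$ and the factor $L/m$ give the same conclusion for the terms in which some $\lambda$ lies outside $[\eps,1/\eps]$ or some $|x|$ exceeds $1/\eps$.

On compact sets, \eqref{eq:llt} turns the weight into a Riemann sum of exactly the order \eqref{eq:order}. So only schemes in $\fS$ contribute in the limit. The scheme and the rescaled parameters converge in law, with density proportional to the product of $q_{2\lambda}(\sigma)p_\lambda(x)$ over the edges. In particular this product is integrable.

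Now cut each edge at its midpoint. Given $(m,L,\Delta)$, the first half has parameters $(m',L',\Delta')$, where $L'=\lfloor L/2\rfloor$, with probability
\[
\frac{N(m',L',\Delta')\,N(m-m',L-L',\Delta-\Delta')}{N(m,L,\Delta)} .
\]
Both $(q_a)$ and $(p_\lambda)$ are convolution semigroups. By \eqref{eq:llt} and Scheff\'e's lemma, the parameters of all the segments therefore converge to the law \eqref{eq:density}.

Given these parameters, the trees $F_f$ are independent and uniform. Each consists of a bridge of the walk $X$ along the spine and an independent uniform labeled forest. When $(\sigma,\lambda,x)$ converges in $(0,\infty)^2\times\R$, the rescaled bridge converges to $\beta$, and the rescaled contour and label functions of the forest converge to $(Y,W)$, in the notation of Construction \ref{constr:piece}; see \cite[Section 5]{Be10}. This proves (i).

For (ii), choose a compact set that contains the rescaled parameters of all the segments with probability at least $1-\eps$. By \eqref{eq:llt}, all configurations of parameters in this set have comparable probabilities. A segment $f$ is never a loop, and it is never the only segment. So $m$, $L$ and $\Delta$ for $f$ can be taken as three of the free coordinates, with ranges of orders $n$, $n^{1/2}$ and $n^{1/4}$. On the compact set, each value of this triple thus has probability $O(n^{-7/4})$.

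Under $\mathbf R_n$, the same value has probability
\[
\frac{N(m,L,\Delta)}{n\cdot\frac12\binom{2m}m3^m},
\]
which by \eqref{eq:llt} is at least a constant times $n^{-7/4}$. Given the triple, the tree is uniform under both laws. This proves (ii).
\qed

\end{document}
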